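\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\newcommand{\ii}{{\rm i}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathbf{m}}
\newcommand{\ttk}{\mathtt{k}}
\newcommand{\tte}{\mathtt{e}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\title{Irreversible filamentation of Euler-$\alpha$ patches\\ arbitrarily close to Rankine vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every $\alpha>0$ we construct Euler-$\alpha$ vortex patches which start arbitrarily close to the unit disc in the $C^\infty$ topology, overturn in finite time, and never become star-shaped again. Their perimeter or their curvature is unbounded as $t\to\infty$. Among centrally symmetric patches near the disc, the same behavior holds on an open and dense subset of $C^{1+\beta}$ for $\beta<1/4$. The overturning is caused by a resonance between three Kelvin waves and the motion of the boundary particles. Its irreversibility comes from a winding functional, in the spirit of Birkhoff's theory of twist maps.
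\end{abstract}

\tableofcontents

\section{Euler-$\alpha$ patches and main results}

The Euler-$\alpha$ model \cite{HMR} describes an ideal fluid whose velocity is filtered at a length scale $\alpha>0$. In the plane, its vorticity form is
\begin{equation}\label{Ea}
\partial_t\boldsymbol\omega+\mathbf v\cdot\nabla\boldsymbol\omega=0,\qquad \mathbf v=\nabla^\perp(G*\boldsymbol\omega),\qquad G(x)\triangleq\tfrac1{2\pi}\big(\log|x|+K_0(\lambda|x|)\big),\qquad\lambda\triangleq\tfrac1\alpha ,
\end{equation}
where $K_0$ is a modified Bessel function. If $D_0$ is a bounded domain, the datum $\mathbf 1_{D_0}$ generates a unique global solution $\mathbf 1_{D_t}$, with $D_t=\Phi_t(D_0)$ and $\Phi_t$ the area-preserving flow of $\mathbf v$; see \cite{OS}. The unit disc $\mathbb D$ gives a stationary solution, the Rankine vortex. We identify $\mathbb R^2$ with $\mathbb C$ and describe nearby patches by
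$$x=\rho e^{\ii\theta},\qquad y\triangleq\tfrac12(\rho^2-1),\qquad D[r]\triangleq\{y<r(\theta)\}.$$
This paper concerns the long-time behavior of the patch issued from $D[r_0]$ when $r_0$ is small and smooth.

\medskip
\noindent$\blacktriangleright$ \textbf{Recurrent motions.}\\
Roulley \cite{R} proved that \eqref{Ea} has uniformly rotating patches near $\mathbb D$ for every $\alpha$. He also obtained time quasi-periodic patches, for $\alpha$ in Cantor sets of asymptotically full measure. For related models we refer to \cite{Bu,HXX} on rotating patches and to \cite{BHM,HHM,HR} on quasi-periodic ones. The solutions of \cite{R} remain small regular graphs for all time. It is natural to ask whether all small smooth perturbations do so.

\medskip
\noindent$\blacktriangleright$ \textbf{Filamentation.}\\
For the Euler equations, Dritschel's computations \cite{D} suggest that weak waves on a vorticity interface steepen, fold over and shed filaments. The initial stage of this process is modeled by the amplitude equations of \cite{D,BH,CDG}. Growth of the perimeter near an equilibrium has been studied on long finite time intervals in \cite{CJ,MR}, and in infinite time in \cite{DEJ,Br}. In those works the data are close to the equilibrium only in a weak sense, and the differential rotation acts on a protrusion or a separate component which is present from the start.

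For data that are small in a strong norm, Maspero and Murgante \cite{MM} found a mechanism of norm growth based on a resonant transport term. It was applied to water waves in \cite{LMMT}. These results give arbitrarily large but finite growth. Unbounded orbits, whose existence for Hamiltonian equations on compact domains is a question of Bourgain \cite{Bo}, require control for infinite time. To our knowledge, neither overturning nor infinite-time growth has been established before for $C^\infty$-small perturbations of a circular patch.

Let $\Per(t)$ be the length of $\partial D_t$. For $0<\beta\leqslant1$, let $\kappa_\beta(t)$ be the $\beta$-H\"older seminorm of its unit tangent as a function of arclength. Thus $\kappa_1$ is the maximal curvature.

\begin{defin}
A domain $D\ni0$ is \emph{overturned} if for some $x\in D$ the segment $[0,x]$ contains a point outside $\overline D$. A solution \emph{filaments} if the following two properties hold.
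\begin{enumerate}[label=\textnormal{(F\arabic*)}]
\item There is $t_0>0$ such that $D_t$ is overturned for every $t\geqslant t_0$.
\item Either $\displaystyle\sup_{t\geqslant0}\Per(t)=\infty$, or $\displaystyle\int_0^\infty\kappa_\beta(t)^{-2/\beta}dt<\infty$ for every $\beta\in(0,1]$.
\end{enumerate}
\end{defin}

The second alternative in (F2) implies $\limsup_{t\to\infty}t^{-\beta/2}\kappa_\beta(t)=\infty$. In either case, the boundary is unbounded in $C^{1+\beta}$ for every $\beta>0$. Our main result is the following.

\begin{theo}\label{main}
Let $\alpha>0$, $s\in\mathbb N$ and $\delta>0$. There is a $\pi$-periodic trigonometric polynomial $r_0$ with $\|r_0\|_{C^s}<\delta$ such that the solution of \eqref{Ea} issued from $D[r_0]$ filaments. For $\alpha$ in a dense $G_\delta$ subset of $(0,\infty)$, independent of $s$ and $\delta$, one can also require $|D[r_0]|=\pi$.
\end{theo}

\begin{remark}
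\begin{enumerate}[label=(\roman*)]
\item The condition $|D[r_0]|=\pi$ says that $r_0$ has zero mean, which is the phase space of \cite{R}. Hence, for generic $\alpha$, the Hamiltonian equation for $r$ studied there has arbitrarily small smooth solutions which break down in finite time.
\item Every $\pi$-periodic $C^1$ datum which is uniformly close enough to $r_0$ also filaments.
\item We do not decide which alternative of \textnormal{(F2)} occurs. The proof uses $\alpha>0$ in an essential way, and nothing is claimed for the Euler equations.
\end{enumerate}
\end{remark}

The infinite-time part of Theorem \ref{main} is a consequence of a general statement.

\begin{theo}\label{irrev}
For every $\alpha>0$ there is $\delta_0>0$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Let $r_0\in C^1$ be $\pi$-periodic with $\|r_0\|_{L^\infty}\leqslant\delta_0$. If $D_{t_0}$ is overturned for one time $t_0>0$, then the solution filaments.
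\item Let $0\leqslant\beta<\frac14$. Among $\pi$-periodic functions $r_0\in C^{1+\beta}$ with $\|r_0\|_{C^1}<\delta_0$, the filamenting data form an open and dense set for the $C^{1+\beta}$ topology.
\end{enumerate}
\end{theo}

We now outline the proofs. The disc is stable in $L^1$ by conservation of angular momentum \cite{WP,SV}. Since $G$ is smoothing, the velocity therefore stays $C^2$-close to a flow whose angular velocity decreases with the radius. We count, with signs, the times at which a patch particle and an exterior particle lie on one ray with the patch particle farther out. The total count is bounded by the square of the perimeter. Negative signs occur only near the center or far away, and are dominated by the positive ones. This gives (F1). For (F2), we show that an overturned patch with a regular boundary hides exterior fluid at a definite rate. This adapts the area argument behind Birkhoff's invariant curve theorem \cite{Bi,He}. Twist has been used in other ways for the Euler equations in \cite{DEJ}.

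To make a small patch overturn, we superpose three Kelvin waves of amplitude $\eps$. For a dense set of $\alpha$, their wavenumbers can be chosen so that their cubic interaction is stationary relative to the boundary particles. It then compresses the boundary at a rate $\sigma\asymp\eps^3$. This is a resonant transport term of the kind introduced in \cite{MM,LMMT}; the role of hyperbolic points in filamentation was observed numerically in \cite{PFZ}. A short ripple added to this background has a slope which grows at least like $e^{3\sigma t/2}$, while its $L^2$ norm grows at most like $e^{\sigma t}$. The ripple therefore becomes steep before it can affect the background.

\section{The velocity field near the Rankine vortex}

All constants are locally uniform in $\lambda>0$, and $B_R$ is the disc of radius $R$ centered at the origin. We write $\Psi_D\triangleq G*\mathbf 1_D$ and $\Psi\triangleq\Psi_{D_t}$. In the coordinates $(\theta,y)$ the area element is $d\theta\,dy$, and particles move by
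$$\dot\theta=\varpi\triangleq\partial_y\Psi,\qquad\dot y=-\partial_\theta\Psi .$$
The series expansion of $K_0$ gives
\begin{equation}\label{Gstruct}
G(x)=|x|^2g_1(|x|^2)\log|x|+g_2(|x|^2),\qquad g_1,g_2\text{ entire}.
\end{equation}
Together with the exponential decay of $K_0$, this yields
\begin{equation}\label{Gbounds}
|\nabla G|\leqslant\frac C{1+|x|},\qquad|\nabla^2G|\leqslant C\,\frac{1+\log_+(1/|x|)}{1+|x|^2},\qquad|\nabla^3G|\leqslant\frac C{|x|}.
\end{equation}
Hence $\mathbf v$ is bounded in $C^2$ and $\Phi_t$ is a $C^2$ diffeomorphism. Moreover,
$$|\nabla G(x)-\nabla G(x')|\leqslant C|x-x'|\big(1+\log_+\tfrac1{|x|}+\log_+\tfrac1{|x'|}\big).$$
So two solutions of bounded area satisfy $\|\mathbf v-\mathbf v'\|_\infty\leqslant C|D_0\triangle D_0'|+C\|\Phi_t-\Phi_t'\|_\infty$. By Gronwall's lemma, the flow depends continuously on the initial patch. The winding number of $\partial D_t$ around a point off this curve is stable under uniform perturbations. Thus \emph{being overturned at a given time is an open condition on $r_0$ in the uniform norm}.

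The angular velocity of the Rankine vortex is
$$\Omega(\rho)=\frac12-\frac{K_1(\lambda)I_1(\lambda\rho)}\rho\quad(\rho\leqslant1),\qquad\Omega(\rho)=\frac1{2\rho^2}-\frac{I_1(\lambda)K_1(\lambda\rho)}\rho\quad(\rho\geqslant1).$$
Inside the disc, $\rho\,\Omega'=-\lambda K_1(\lambda)I_2(\lambda\rho)$. Outside, $\rho^3\Omega'=-1+\lambda I_1(\lambda)\rho^2K_2(\lambda\rho)$, which is decreasing. Consequently
\begin{equation}\label{twist0}
\Omega'<0\ \text{ on }(0,\infty),\qquad\Omega'(\rho)\leqslant b\rho^{-3}\ \text{ for }\rho\geqslant1,\qquad b\triangleq\Omega'(1)<0 .
\end{equation}

From now on $D_0=D[r_0]$, where $r_0\in C^1$ is $\pi$-periodic and $\|r_0\|_\infty\leqslant\delta_0$. By symmetry the origin is a fixed particle of the patch.

\begin{lem}\label{lem flow}
Given $\eta>0$, if $\delta_0$ is small enough then for all $t$ we have $|D_t\triangle\mathbb D|\leqslant\eta$ and $\|\nabla(\Psi-\Psi_{\mathbb D})\|_{C^2}\leqslant\eta$. Furthermore,
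\begin{gather}
|\dot\rho|\leqslant\eta,\qquad|\varpi-\Omega|\leqslant\eta(1+\rho^2)^{-1},\label{flow1}\\
|\partial_\rho(\varpi-\Omega)|\leqslant\eta\rho^{-3}+C|D_t\setminus B_4|^{1/2}\qquad\text{for }\rho\geqslant\tfrac18.\label{flow2}
\end{gather}
In particular, for small $\eta$, on every ray
\begin{equation}\label{twist}
\varpi(\rho')>\varpi(\rho)\qquad\text{whenever}\quad\rho'<\rho,\quad\rho>\tfrac14,\quad\rho'<3 .
\end{equation}
\end{lem}

\begin{proof}
Conservation of area and of angular momentum gives
\begin{equation}\label{cons}
\int_{D_t\triangle\mathbb D}\big||x|^2-1\big|dx=\int_{D_t}(|x|^2-1)dx-\int_{\mathbb D}(|x|^2-1)dx=\int_0^{2\pi}r_0^2\,d\theta .
\end{equation}
Thus $\int_{D_t\triangle\mathbb D}(1+|x|)dx$ is small, uniformly in time. The three kernels in \eqref{Gbounds} are $O(1/|x|)$, so the perturbation of the velocity is $O(|D_t\triangle\mathbb D|^{1/2})$ in $C^2$. It vanishes at the origin. It also decays like $1/\rho$ with a small constant, since $|x||\nabla G(x-x')|\leqslant C(1+|x'|)$. This proves \eqref{flow1}.

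For \eqref{flow2}, split $D_t\triangle\mathbb D$ into its parts inside and outside $B_4$. Use \eqref{Gbounds} on the first part and $\nabla^2G\in L^2$ on the second. Finally, \eqref{twist} follows from \eqref{flow2} if both radii lie in $[\frac18,4]$. Otherwise $\Omega(\rho')-\Omega(\rho)$ is bounded below and we apply \eqref{flow1}.
\end{proof}

If $(\tau_1,\tau_2)$ is a tangent vector transported by the flow in the coordinates $(\theta,y)$, then $\chi\triangleq\tau_1/\tau_2$ satisfies
\begin{equation}\label{ricc}
\dot\chi=\Psi_{yy}+2\Psi_{\theta y}\chi+\Psi_{\theta\theta}\chi^2 .
\end{equation}
When $\|r_0'\|_\infty<1$, let $[0,T^*)$ be the maximal interval on which $D_t=D[r(t)]$ with $\|\partial_\theta r(t)\|_\infty<1$.

\begin{lem}\label{lem steep}
Let $\delta_0$ be small. Then $\|r(t)\|_\infty\leqslant C\delta_0^{2/3}$ on $[0,T^*)$. If $T^*<\infty$, the patch is overturned at some later time.
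\end{lem}

\begin{proof}
The bound follows by interpolation, since \eqref{cons} says that $\|r(t)\|_{L^2}$ is constant. If $T^*<\infty$, the tangent at some boundary particle has $|\chi(T^*)|=1$, and $|\chi|>1$ before. By \eqref{flow1} this particle stays near $y=0$ for $|t-T^*|\leqslant4/|b|$. During that time, \eqref{ricc} and Lemma \ref{lem flow} give $\dot\chi\leqslant b/2$ whenever $|\chi|\leqslant2$.

It follows that $\chi(T^*)=1$ and that $\chi$ then decreases through $0$. The positively oriented boundary then has $\tau_1<0$ at this particle. On the ray through it, the patch lies just beyond the particle and the exterior lies just before it.
\end{proof}

\section{Irreversibility of overturning}

This section proves Theorem \ref{irrev}. We fix $\eta$ small and put $E_t\triangleq\mathbb C\setminus\overline{D_t}$.

\subsection{The winding functional}

For $x\in\overline{D_t}$ and $x'\in E_t$, define
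$$\Theta_t(x,x')\triangleq-\operatorname{Im}\int_0^x\frac{d\zeta}{\zeta-x'},$$
where the path is taken in the simply connected set $\overline{D_t}$. This is a branch of $-\arg(1-x/x')$ which is continuous along pairs of particles. It belongs to $\pi+2\pi\mathbb Z$ exactly when $x$ and $x'$ lie on one ray with $\rho>\rho'$. We call this event a \emph{crossing}. At a crossing,
\begin{equation}\label{Thetadot}
\dot\Theta=\frac\rho{\rho-\rho'}\big(\varpi(x')-\varpi(x)\big),
\end{equation}
and we give the crossing the sign of this number. Let $\mathtt N_t$ be the integer nearest to $\Theta_t/2\pi$, and set
\begin{align*}
W(t)&\triangleq\int_{D_t}\int_{E_t}\mathtt N_t(x,x')\,dx'dx,\qquad\qquad\mathcal M(t)\triangleq|E_t\cap B_{1/2}|+|D_t\setminus B_3|,\\
Q_\pm(t)&\triangleq\int_0^{2\pi}\!\!\iint_{y>y'}\mathbf 1_{D_t}(\theta,y)\mathbf 1_{E_t}(\theta,y')\big(\varpi(\theta,y')-\varpi(\theta,y)\big)_\pm dy\,dy'd\theta .
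\end{align*}

\begin{prop}\label{prop W}
For all $T\geqslant0$,
\begin{equation}\label{West}
c\int_0^T\mathcal M\,dt\leqslant\frac12\int_0^TQ_+dt\leqslant W(T)\leqslant C\Per(T)^2 .
\end{equation}
If $D_{t_0}$ is overturned and $t_0>0$, then $D_t$ is overturned for all $t\geqslant t_0$.
\end{prop}

\begin{proof}
$\blacktriangleright$ \emph{Upper bound.} The function $\Theta_t(\cdot,x')$ is harmonic and vanishes at $0$. Hence
$$\pi|\mathtt N_t|\leqslant|\Theta_t|\leqslant\int_{\partial D_t}\frac{|d\zeta|}{|\zeta-x'|}.$$
Also $\mathtt N_t=0$ for $|x'|>\Per(t)$. Integration gives the last inequality in \eqref{West}. If $D_t$ is not overturned, then $|\Theta_t|<\pi$ on the connected set $D_t\times E_t$, and so $W(t)=0$.

$\blacktriangleright$ \emph{Counting crossings.} Consider the map which sends a crossing $(t,\theta,y,y')$ to the initial positions of its two particles. It is $C^1$, and its Jacobian is $|\varpi(\theta,y')-\varpi(\theta,y)|$ because the flow preserves area. By the area formula, almost every pair has finitely many crossings during a bounded time interval, all of them transversal. Moreover the number of crossings of sign $\pm$, integrated over all pairs, equals $\int Q_\pm dt$. Therefore
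\begin{equation}\label{Wflux}
W(T)=\int_0^T(Q_+-Q_-)dt .
\end{equation}

$\blacktriangleright$ \emph{Negative crossings.} By \eqref{twist}, they require $\rho\leqslant\frac14$ or $\rho'\geqslant3$. In the first case the integrand of $Q_-$ is at most $2\eta$. In the second case \eqref{twist0} and \eqref{flow1} force $\rho'\geqslant\rho/2$. The integrand is then at most $8\eta\rho^{-2}$, and $y'$ ranges over an interval of length at most $\rho^2/2$. Hence $Q_-\leqslant C\eta\mathcal M$.

$\blacktriangleright$ \emph{Positive crossings.} By \eqref{flow1}, $\mathcal M=0$ on $[0,1]$. Let $t\geqslant1$ and $x'\in E_t\cap B_{1/2}$. Consider the particles located in $0.75<\rho<0.8$ at time $t$. Throughout $[t-1,t]$, the particle $x'$ rotates faster than all of them, by at least a fixed amount. It has therefore overtaken all those in a sector of fixed area. All of this sector, except for an area at most $\eta$, belongs to the patch. In the same way, each $x\in D_t\setminus B_3$ has been overtaken by a fixed area of exterior particles from $1.5<\rho<2$. Thus
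\begin{equation}\label{MQ}
\mathcal M(t)\leqslant C\int_{t-1}^tQ_+ ,
\end{equation}
with $C$ independent of $\eta$. Integrating in $t$ and using \eqref{Wflux} proves \eqref{West} for small $\eta$.

$\blacktriangleright$ \emph{Persistence.} Let $D_{t_0}$ be overturned. We claim that $\int_0^{t_0}Q_+>0$. If $\mathcal M(t_0)>0$, this follows from \eqref{MQ}. Otherwise there is a crossing pair in $D_{t_0}\times E_{t_0}$ with $\frac12\leqslant\rho'<\rho\leqslant3$, and the claim follows from \eqref{twist} and continuity. So $W(t)>0$ for every $t\geqslant t_0$, and $D_t$ is overturned.
\end{proof}

\subsection{Loss of regularity in infinite time}

\begin{proof}[Proof of Theorem \ref{irrev}-(i)]
It remains to prove (F2). Assume that the perimeter is bounded, so that $D_t\subset B_{R_0}$ for some $R_0\geqslant4$. Constants may now depend on $R_0$. By \eqref{West}, $\mathcal M$ is integrable. By \eqref{flow1},
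\begin{equation}\label{empty}
|E_t\cap B_{0.45}|+|D_t\setminus B_4|\leqslant\int_{t-1}^t\mathcal M\longrightarrow0 .
\end{equation}
Hence \eqref{twist0} and \eqref{flow2} provide $t_1\geqslant t_0$ and $c_1>0$ such that
\begin{equation}\label{latetwist}
\Psi_{yy}\leqslant-c_1\qquad\text{for }t\geqslant t_1,\quad\tfrac18\leqslant\rho\leqslant R_0+1 .
\end{equation}
Call $x'\in E_t$ \emph{visible} if the half-line $\{ax':a>1\}$ misses $\overline{D_t}$, and \emph{hidden} otherwise. Visibility is equivalent to $|\Theta_t(\cdot,x')|<\pi$ on $\overline{D_t}$. For $t\geqslant t_1+1$, let $\mathcal S_t$ be the set of visible points with $\rho\geqslant\frac13$ whose particle is hidden at some time in $[t-1,t+1]$.

$\blacktriangleright$ \emph{The function $|\mathcal S_t|$ is integrable.} Fix an exterior particle, and a maximal subinterval of $[t_1,\infty)$ on which it stays in $\{\rho>\frac14\}$. On this interval all its crossings are positive, by \eqref{Thetadot} and \eqref{latetwist}. So an inequality $\Theta\geqslant\pi$ persists forward in time, and an inequality $\Theta\leqslant-\pi$ persists backward. The times of visibility therefore form a subinterval. During the maximal interval, the particle thus belongs to $\mathcal S_t$ for a total time at most $2$.

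Suppose first that the particle never meets $\overline{B_{1/4}}$ after $t_1$. It can belong to some $\mathcal S_t$ only if it is hidden at time $t_1$ or hidden at all large times. Hidden points lie in $B_{R_0}$, so these particles have total area at most $2|B_{R_0}|$. For any other particle, each maximal interval on which it reaches $\rho=\frac13$ includes at least one unit of time spent in $B_{1/2}$. By Fubini's theorem,
\begin{equation}\label{Sint}
\int_{t_1+1}^\infty|\mathcal S_t|\,dt\leqslant4|B_{R_0}|+2\int_0^\infty\mathcal M\,dt<\infty .
\end{equation}

$\blacktriangleright$ \emph{Steep pairs cross.} Take two particles lying in $\frac13\leqslant\rho\leqslant R_0$ at time $t\geqslant t_1+1$. The ratio $\chi=\Delta\theta/\Delta y$ of their coordinate differences satisfies \eqref{ricc}, with coefficients averaged over the segment joining them in the $(\theta,y)$ plane. By \eqref{latetwist} there is $0<\vartheta\leqslant c_1/2$ such that $\dot\chi\leqslant-c_1/2$ on $[t-1,t+1]$ whenever $|\chi|\leqslant\vartheta$. So if $|\Delta\theta|\leqslant\vartheta\Delta y$ at time $t$, then $\Delta\theta=0<\Delta y$ at some time in $[t-1,t+1]$.

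$\blacktriangleright$ \emph{Lower bound for $|\mathcal S_t|$.} Put $\Lambda\triangleq2/\vartheta$ and
$$Y(\theta)\triangleq\max_{(\theta',y')\in\overline{D_t}}\big(y'-\Lambda\operatorname{dist}(\theta,\theta')\big).$$
If the graph of $Y$ were contained in $\overline{D_t}$, it would be a Jordan curve contained in $\partial D_t$, hence equal to it. This is impossible because $D_t$ is overturned. So for some $\theta$ the maximum is attained at a point $a=(\theta_a,y_a)\in\partial D_t$ with $\theta_a\neq\theta$. By maximality, the boundary has slope $\pm\Lambda$ at $a$, and the cone
$$\mathcal C\triangleq\{(\theta',y'):\ y'-y_a>\Lambda|\theta'-\theta_a|\}$$
misses $\overline{D_t}$. All points of $\mathcal C$ are visible. By \eqref{empty}, the radius of $a$ is at least $0.4$ for large $t$.

Let $\ell\triangleq c\min(1,\kappa_\beta(t)^{-1/\beta})$ with $c$ small. Following the boundary upward from $a$, we reach a point $x$ at height $y_a+\ell$ whose angle differs from $\theta_a$ by at most $\frac34\vartheta\ell$. If $x'\in\mathcal C$ has height at most $y_a+\ell/8$, then the pair $(x,x')$ satisfies
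$$|\Delta\theta|\leqslant\tfrac{13}{16}\vartheta\ell\leqslant\vartheta\Delta y .$$
Hence $x'\in\mathcal S_t$, and $|\mathcal S_t|\geqslant\vartheta\ell^2/128$. Since $\kappa_\beta\geqslant\Per^{-\beta}$ is bounded below, (F2) follows from \eqref{Sint}.
\end{proof}

\subsection{Generic overturning in H\"older spaces}

\begin{proof}[Proof of Theorem \ref{irrev}-(ii)]
Openness follows from (i) and the openness of overturning. For density, consider a datum which never overturns. Then $T^*=\infty$ by Lemma \ref{lem steep}. Let $N$ be large and even, and put $h\triangleq2\pi/N$ and $T\triangleq h^{-1/4}$.

For each arc $[ih,(i+1)h]$, follow the boundary particles starting above its endpoints and its midpoint. Let $(\Delta_1,Y_1)$ and $(\Delta_2,Y_2)$ be the two successive chords in the $(\theta,y)$ plane. Put $\Delta\triangleq\Delta_1+\Delta_2$ and $\mathcal A\triangleq\Delta_1Y_2-\Delta_2Y_1$. We have $|Y_i|\leqslant\Delta_i$, and the velocity is divergence-free and bounded in $C^2$. Expanding it at the middle particle gives
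$$|\dot\Delta|\leqslant C\Delta,\qquad|\dot{\mathcal A}|\leqslant C\Delta^3,\qquad\frac d{dt}\frac{\Delta_1}\Delta=-\Psi_{yy}\frac{\mathcal A}{\Delta^2}+O(\Delta),\qquad\Psi_{yy}\leqslant\frac b2 .$$
The $N$ lengths $\Delta$ add up to $2\pi$. So $\int_0^T\Delta\leqslant4Th$ for at least three quarters of the arcs. For these arcs, the bound on $\dot\Delta$ gives $\sup_{[0,T]}\Delta\leqslant CTh$, and hence
$$|\mathcal A(t)-\mathcal A(0)|\leqslant C(Th)^3=Ch^{9/4}.$$
Suppose that $|\mathcal A(0)|$ exceeds twice this bound. Then $\mathcal A$ keeps its sign and at least half its size. Since $0<\Delta_1/\Delta<1$, Jensen's inequality gives
$$|\mathcal A(0)|\,T(4h)^{-2}\leqslant|\mathcal A(0)|\int_0^T\Delta^{-2}\leqslant C .$$
In both cases $|\mathcal A(0)|\leqslant Ch^{9/4}$. In other words,
$$\big|r_0(ih)-2r_0(ih+\tfrac h2)+r_0(ih+h)\big|\leqslant C_0h^{5/4}$$
for at least three quarters of the indices, with $C_0$ independent of $r_0$. This cannot hold for both $r_0$ and $r_0+C_0h^{5/4}\cos(N\theta)$. The second datum therefore overturns, and it tends to $r_0$ in $C^{1+\beta}$ as $N\to\infty$.
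\end{proof}

\section{Overturning of small smooth perturbations}

The goal of this section is the following statement.

\begin{prop}\label{prop over}
Let $I\subset(0,\infty)$ be a compact interval of positive length, $s\geqslant1$ and $\delta>0$. For some $\lambda\in I$ there is a $\pi$-periodic trigonometric polynomial $r_0$, with zero mean and $\|r_0\|_{C^s}<\delta$, whose solution overturns.
\end{prop}

\subsection{The contour dynamics equation and its expansion}

As long as $D_t=D[r(t)]$, the function $r$ solves
\begin{equation}\label{cde}
\partial_tr+\partial_\theta\mathcal P(r)=0,\qquad\mathcal P(r)(\theta)\triangleq\Psi_{D[r]}\big(\theta,r(\theta)\big).
\end{equation}
We regard $\mathcal P$ modulo constants. Put $V(r)\triangleq\partial_y\Psi_{D[r]}(\theta,r(\theta))$ and $V_0\triangleq\Omega(1)$. With $\mathcal G(\theta,y,y')\triangleq G(\rho e^{\ii\theta}-\rho')$, we have
\begin{equation}\label{layer}
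\Psi_{D[r]}(\theta,y)=\Psi_{\mathbb D}(y)+\int_0^{2\pi}\!\!\int_0^{r(\theta')}\mathcal G(\theta-\theta',y,y')\,dy'd\theta' .
\end{equation}
The frequencies of the Kelvin waves, relative to the boundary particles, are
$$\mu_p\triangleq\tfrac12-pI_p(\lambda)K_p(\lambda)\quad(p\geqslant1),\qquad\mu_{-p}\triangleq-\mu_p .$$
Their properties are collected in Lemma \ref{lem mu}. We denote by $\mu(D)$ the corresponding Fourier multiplier.

\begin{lem}\label{lem exp}
If $r$ is small and depends smoothly on $\theta$ and on finitely many parameters, then $\partial_\theta\mathcal P(r)$ and $V(r)$ are smooth in these variables and in $\lambda$. For $r$ of zero mean, the Taylor expansions at $r=0$ begin with
\begin{align*}
\mathcal P(r)&=V_0r-D^{-1}\mu(D)r+\tfrac b2r^2+r\,\Gamma r+\tfrac12\Gamma(r^2)+\mathcal P^{(3)}(r,r,r)+\cdots,\\
V(r)&=V_0+br+\Gamma r+V^{(2)}(r,r)+V^{(3)}(r,r,r)+\cdots .
\end{align*}
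Here $\Gamma$ is a Fourier multiplier with symbol $|\gamma_p|\leqslant C(1+|p|)^{-3}$. The multilinear maps $\mathcal P^{(3)}$ and $V^{(2)}$ are bounded on $C^0$, and $V^{(3)}$ is bounded from $(C^1)^3$ to $C^0$.
\end{lem}

\begin{proof}
For a smooth embedded closed curve $X$, the quotient $|X(\theta)-X(\theta')|^2/\sin^2\frac{\theta-\theta'}2$ is smooth and positive. So \eqref{Gstruct} gives
\begin{equation}\label{kernel}
G\big(X(\theta)-X(\theta')\big)=a_1(\theta,\theta')\sin^2\tfrac{\theta-\theta'}2\,\log\big|\sin\tfrac{\theta-\theta'}2\big|+a_2(\theta,\theta'),
\end{equation}
where $a_1,a_2$ are smooth, also in any parameters. Smoothness then follows from $\mathbf v(x)=-\oint_{\partial D}G(x-\zeta)d\zeta$. For $X=\sqrt{1+2r}\,e^{\ii\theta}$, the quotient above is an analytic function of $r\in C^1$ with values in $C^0$. The same is therefore true of $V$, which bounds $V^{(3)}$.

For the other terms we expand \eqref{layer} in $(y,y')$. They involve only three derivatives of $\Psi_{\mathbb D}\in C^3$ and two derivatives of $\mathcal G$. By \eqref{Gbounds}, the latter are dominated by the integrable function $C(1+|\log|\sin\frac\theta2||)$. The linear term is given by \eqref{fourier}. The operator $\Gamma$ is the convolution with
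$$\partial_y\mathcal G(\theta,0,0)=\partial_{y'}\mathcal G(\theta,0,0)=\tfrac12\partial_\rho\big[G(\rho e^{\ii\theta}-\rho)\big]_{\rho=1}.$$
This kernel has the form \eqref{kernel}, so its Fourier coefficients are $O(|p|^{-3})$.
\end{proof}

\subsection{Resonant triples of Kelvin waves}

By Lemma \ref{lem mu}, we may shrink $I$ so that $p\mapsto\mu_p$ is injective for every $\lambda\in I$. Let $\m$ be an even positive integer and put $g\triangleq2\m$. For positive integers $j,k,l$ and $n\in\mathbb Z^3$, write
$$\jmath\triangleq(j,k,l),\qquad\bar\mu\triangleq(\mu_j,\mu_k,\mu_l),\qquad n^*\triangleq(-1,1,1),\qquad|n|\triangleq|n_1|+|n_2|+|n_3| .$$

\begin{lem}\label{lem triple}
Let $M\geqslant3$. There are multiples $j,k,l$ of $\m$, with $j$ arbitrarily large, $k=j+g$ and $l^2\sim j^3/2g$, and there is an interior point $\lambda_*$ of $I$, at which the following hold.
\begin{enumerate}[label=(\roman*)]
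\item The function $n^*\cdot\bar\mu$ vanishes and changes sign. If $0<|n|\leqslant3$ and $n\neq\pm n^*$, then $n\cdot\bar\mu\neq0$.
\item If $2\leqslant|n|\leqslant M$, then $n\cdot\jmath\neq0$ and $n\cdot\bar\mu\neq\mu_{n\cdot\jmath}$.
\item Let $0<|n|\leqslant3$ and $p,q\in\m\mathbb Z\setminus\{0\}$ satisfy
\begin{equation}\label{mel}
p+q=n\cdot\jmath,\qquad\mu_p+\mu_q=n\cdot\bar\mu .
\end{equation}
Then $|n|=2$ and $|p|,|q|\in\{j,k,l\}$.
\end{enumerate}
\end{lem}

\begin{proof}
All asymptotics are for $j\to\infty$ with $\m$ and $M$ fixed. We look for $\jmath=\m(\mathtt x-1,\mathtt x+1,\mathtt y/2)$ with $\mathtt y$ even. By \eqref{muasym},
$$\frac{\lambda^2}{\m^2(\mu_j-\mu_k)}=\mathtt x^3+f(\lambda)\mathtt x+O(1),\qquad\frac{\lambda^2}{\m^2\mu_l}=\mathtt y^2+O(1),\qquad f(\lambda)\triangleq\frac{2c_\lambda}{\m^2}-2 .$$
We use the identity
$$\mathtt y^2-\mathtt x^3=8\mathtt a^3\mathtt b^3+36\mathtt b^4\qquad\text{for}\qquad\mathtt x=\mathtt a^4+4\mathtt a\mathtt b,\quad\mathtt y=\mathtt a^6+6\mathtt a^3\mathtt b+6\mathtt b^2 .$$
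Fix a compact interval $J\not\ni0$ of positive length in the interior of $f(I)$. Let $\mathtt b$ be an integer of large modulus with the sign of $J$. Let $\mathtt a>0$ be any even integer with $8\mathtt b^3/\mathtt a\in J$. Then
$$\frac{\mathtt y^2-\mathtt x^3}{\mathtt x}=\frac{8\mathtt b^3}{\mathtt a}+o(1).$$
So the analytic function $n^*\cdot\bar\mu$ has opposite signs at the endpoints of $I$. Let $\lambda_*$ be a point where it changes sign. At this point put $d\triangleq\mu_l=\mu_j-\mu_k$, so that $d\sim2g\mu_j/j$. With $n_0\triangleq n_1+n_2$ and $\tau\triangleq n_3-n_2$, we have
$$n\cdot\bar\mu=n_0\mu_j+\tau d,\qquad Q\triangleq n\cdot\jmath=n_0j+n_2g+n_3l .$$

\textbf{(i)} For bounded $n$, the equality $n\cdot\bar\mu=0$ forces $n_0=\tau=0$, that is, $n\in\mathbb Zn^*$. Similarly $Q=0$ forces $n=0$.

\textbf{(ii)} Suppose that $n\neq0$ and $n\cdot\bar\mu=\mu_Q$. We show that $|n|=1$. If $n_3\neq0$, then $\mu_Q\sim\operatorname{sgn}(n_3)n_3^{-2}d$. This gives $n_0=0$ and $\tau=n_3=\pm1$, so $|n|=1$. If $n_3=n_0=0$, then $\mu_Q$ stays away from zero, which is impossible. If $n_3=0\neq n_0$, then $n_0=\operatorname{sgn}(n_0)n_0^{-2}$, and we may assume $n_0=1$. The equation becomes $\mu_{j+n_2g}=\mu_j+n_2(\mu_k-\mu_j)$. Strict convexity gives $n_2\in\{0,1\}$.

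\textbf{(iii)} We may assume $Q>0$ and $|p|\leqslant|q|$, so that $q\geqslant Q/2$.

$\bullet$ Let $n_0=n_3=0$. Then $n=(-1,1,0)$ and $\mu_q-\mu_{q-g}=-d$. Injectivity forces $q\to\infty$. Strict convexity then gives $q=k$ and $p=-j$.

In all remaining cases $Q\to\infty$, and \eqref{mel} implies $|p|\to\infty$. If moreover $n\cdot\bar\mu>0$, then monotonicity gives $0<p\leqslant Q/2$.

$\bullet$ Let $n_3=0$ and $n_0\in\{1,2,3\}$. For $n_0=1$ we get $\mu_p\geqslant(4-o(1))\mu_j$, which is impossible. For $n_0=2$ we have $|n|=2$. By strict convexity \eqref{mel} has at most one solution with $p\leqslant q$, and there is an obvious one with $p,q\in\{j,k\}$. For $n_0=3$, let $u_*$ be the unique root in $(0,\frac32)$ of
$$u^{-2}+(3-u)^{-2}=3 .$$
It is simple. It is also irrational, because $v=u_*(3-u_*)$ solves $3v^2+2v-9=0$. Expanding \eqref{mel} around $p/j=u_*$ gives
\begin{equation}\label{bad1}
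p=u_*j+C_n+o(1),
\end{equation}
where $C_n$ denotes a constant depending only on $n$ and $\m$.

$\bullet$ Let $n_3>0$ and $n_0=0$. For $n=n^*$, injectivity gives $p=-q$, which contradicts $Q\neq0$. For $n=(0,0,1)$ or $(1,-1,1)$ we have $\tau\in\{1,2\}$ and $\mu_p\geqslant(4-o(1))d$, which is impossible. For $n=(0,0,2)$, convexity gives $p=q=l$. For $n=(0,0,3)$ we find
\begin{equation}\label{bad2}
p=u_*l+o(1).
\end{equation}

$\bullet$ Let $n_3>0$ and $|n_0|\in\{1,2\}$. Since $\mu_q=O(d)$, we have $|p|=O(j)$ and $q\sim n_3l$. Hence
$$\mu_p=n_0\mu_j+\big(\tau-n_3^{-2}+o(1)\big)d .$$
If $|n_0|=1$, this gives $p=n_0j-(\tau-n_3^{-2})g+o(1)$. For $n_3=2$ this contradicts $p\in\m\mathbb Z$, because $g/4=\m/2$. For $n_3=1$ we have $|n|=2$, $p=n_1j+n_2k$ and $q=l$. If $|n_0|=2$, we find
\begin{equation}\label{bad3}
|p|=j/\sqrt2+C_n+o(1).
\end{equation}

It remains to exclude \eqref{bad1}--\eqref{bad3}, which are eleven conditions in total. Each says that some polynomial in $\mathtt a/2$, with a fixed irrational leading coefficient, is within $o(1)$ of an integer. By Weyl's estimate \cite{We}, such a polynomial becomes equidistributed modulo $1$ on long intervals of integers, uniformly in the lower coefficients and in the position of the interval. Here $\mathtt a/2$ ranges over an interval of length comparable to $|\mathtt b|^3$. So for large $|\mathtt b|$ we can choose $\mathtt a$ such that all eleven values are at distance at least $1/100$ from $\mathbb Z$.
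\end{proof}

\subsection{An approximate solution which compresses the boundary}

Take a triple as in Lemma \ref{lem triple}, and let $\lambda$ be close to $\lambda_*$. For $A\in\mathbb C^3$, put $Z_i\triangleq A_ie^{\ii\jmath_i\theta}$. The \emph{charge} of a monomial $Z^{n'}\bar Z^{n''}$ is $n=n'-n''$. The derivative $\partial_{\varphi_i}$ with respect to $\arg Z_i$ multiplies it by $\ii n_i$, and $\partial_\theta=\jmath\cdot\partial_\varphi$.

Let $R$ be a real-valued polynomial in $(Z,\bar Z)$ with real coefficients and no constant term. Equation \eqref{cde} is invariant under rotations, and $\mathcal P$ and $V$ commute with the reflection $\theta\mapsto-\theta$. So $\mathcal P(R)$, normalized to have zero mean, and $V(R)$ are smooth functions of $Z$ near $0$ with real Taylor coefficients.

\begin{lem}\label{lem formal}
There are such a polynomial $R=\sum_i(Z_i+\bar Z_i)+O(|Z|^2)$ with zero mean in $\theta$, a real-valued polynomial $\Xi=O(|Z|)$, a real number $\mathtt w$, and real polynomials in $(|Z_i|^2)_i$
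$$\omega=V_0\jmath-\bar\mu+O(|Z|^2),\qquad\mathtt c=V_0+O(|Z|^2),$$
all continuous in $\lambda$ near $\lambda_*$, such that
\begin{align}
-\omega\cdot\partial_\varphi R+\partial_\theta\mathcal P(R)&=O(|Z|^{M+1}),\label{formal1}\\
V(R)+\big(V(R)\jmath-\omega\big)\cdot\partial_\varphi\Xi&=\mathtt c+2\mathtt w\operatorname{Re}(\bar Z_1Z_2Z_3)+O(|Z|^4).\label{formal2}
\end{align}
The remainders are smooth functions of $Z$.
\end{lem}

\begin{proof}
We argue degree by degree. In \eqref{formal1}, the error of lowest degree has imaginary coefficients and no term of charge $0$. Adding to $R$ a monomial of that degree and of charge $n$ changes this error by $\ii(n\cdot\bar\mu-\mu_{n\cdot\jmath})$ times the monomial. By Lemma \ref{lem triple}-(ii), this removes all terms with $|n|\geqslant2$. The terms with $|n|=1$ are of the form $\ii(Z_i-\bar Z_i)$ times a real polynomial in the squared moduli. They are removed by correcting $\omega_i$.

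In \eqref{formal2} the divisor is $\ii n\cdot\bar\mu$. By Lemma \ref{lem triple}-(i), we can remove all terms of degree at most three except those of charge $0$ and $\pm n^*$. These define $\mathtt c$ and $\mathtt w$.
\end{proof}

\begin{lem}\label{lem w}
If $\m$ is large in terms of $I$, and then $j$ is large, we have $\mathtt w\neq0$ at $\lambda_*$.
\end{lem}

\begin{proof}
$\blacktriangleright$ \emph{A formula for $\mathtt w$.} Put $(p_1,p_2,p_3)\triangleq(-j,k,l)$ and $\varsigma_a\triangleq\mu_{p_a}$, so that $\varsigma_1+\varsigma_2+\varsigma_3=0$. For a nonempty set $S\subset\{1,2,3\}$, consider the product of the corresponding variables among $\bar Z_1,Z_2,Z_3$. Denote its coefficients in $R$, $V(R)$ and $\Xi$ by $R_S$, $V_S$ and $\ii B_S$. Write $p_S\triangleq\sum_{a\in S}p_a$ and $L\triangleq p_{123}=l+g$, and let $\hat a=\{a',a''\}$ be the complement of $\{a\}$.

With $\mathfrak b(p,q)\triangleq b+\gamma_p+\gamma_q+\gamma_{p+q}$, Lemma \ref{lem exp} and \eqref{formal1} give
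\begin{gather*}
R_{\hat a}=\frac{p_{\hat a}\,\mathfrak b(p_{a'},p_{a''})}{\mu_{p_{\hat a}}+\varsigma_a},\qquad R_{123}=\frac L{\mu_L}\Big(\sum_a\mathfrak b(p_a,p_{\hat a})R_{\hat a}+O(1)\Big),\\
V_a=b+\gamma_{p_a},\qquad V_{\hat a}=(b+\gamma_{p_{\hat a}})R_{\hat a}+O(1),\qquad V_{123}=(b+\gamma_L)R_{123}+O(j^2l).
\end{gather*}
In the last formula we used $R_{\hat1},R_{\hat2}=O(j^2l)$ and $R_{\hat3}=O(1)$. Next, \eqref{formal2} gives
$$B_a=\frac{V_a}{\varsigma_a},\qquad B_{\hat a}=\frac{V_{a'}p_{a''}B_{a''}+V_{a''}p_{a'}B_{a'}-V_{\hat a}}{\varsigma_a},\qquad\mathtt w=V_{123}-\sum_a\big(V_{\hat a}p_aB_a+V_ap_{\hat a}B_{\hat a}\big).$$
Substituting, and using $\sum_a\varsigma_a=0$, we obtain
\begin{equation}\label{wformula}
\mathtt w=V_{123}+\sum_aV_aV_{\hat a}\frac{p_{\hat a}-p_a}{\varsigma_a}+\frac{V_1V_2V_3}{\varsigma_1\varsigma_2\varsigma_3}\sum_a\varsigma_a\big(p_a^2+p_{a'}p_{a''}\big).
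\end{equation}

$\blacktriangleright$ \emph{Reduction to a rational function.} Set
$$\mu_\circ\triangleq\frac{\mu_j+\mu_k}2,\qquad u\triangleq\frac{j+k}{2l},\qquad\tte\triangleq\frac gl,\qquad\ttk\triangleq\frac d{\mu_\circ}.$$
Then $(p_a)=l\,(-u+\frac\tte2,\,u+\frac\tte2,\,1)$ and $(\varsigma_a)=\mu_\circ(-1-\frac\ttk2,\,1-\frac\ttk2,\,\ttk)$. By \eqref{muasym},
\begin{equation}\label{sizes}
u^2\sim\ttk\sim\frac{2g}j,\qquad\frac\tte\ttk=\frac u2\big(1+O(j^{-2})\big).
\end{equation}
The remainders displayed above, and the terms containing $R_{\hat3}$, contribute $O(l^3)$ to \eqref{wformula}. Each other term has size at most $C(l/\mu_\circ)^2u^{-2}$ and involves $\gamma_p$ only for $|p|\geqslant j$. In these terms, replace $\gamma_p$ by $0$, and replace $\mu_p$ by $d\,l^2/p^2$ for $p\in\{p_{\hat1},p_{\hat2},L\}$. The relative error is at most $Cl^{-2}$. For large $j$, both constants $C$ depend only on $I$. Since $ul\sim j$, we get
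\begin{equation}\label{wT}
\mathtt w=b^3(l/\mu_\circ)^2\big(T_1+T_2-T_3+\mathcal E\big)+O(l^3),\qquad|\mathcal E|\leqslant C_Ij^{-2}.
\end{equation}
Here, with $q_\pm\triangleq1\pm u+\frac\tte2$, $F_\pm\triangleq q_\pm^{-2}-\frac12$ and $v_\pm\triangleq\mp q_\pm/(1\mp\ttk F_\pm)$,
\begin{gather*}
T_1=\frac{(1+\tte)^3}\ttk(v_++v_-),\qquad T_2=-v_+\frac{1+2u}{1+\ttk/2}+v_-\frac{1-2u}{1-\ttk/2},\\
T_3=\frac{-2u+2u\tte+\ttk(1-2u^2-\tte/2)}{\ttk(1-\ttk^2/4)}.
\end{gather*}

$\blacktriangleright$ \emph{Expansion.} Recall that $\ttk\asymp u^2$ and $\tte\asymp u^3$. We have
\begin{gather*}
q_+F_++q_-F_-=1+2u^2-\tfrac32\tte+2u^4+O(u^5),\\
q_+F_+^2-q_-F_-^2=-\tfrac72u+O(u^3),\qquad q_+F_+^3+q_-F_-^3=\tfrac14+O(u^2).
\end{gather*}
Expanding $v_\pm$ in powers of $\ttk$, we find, up to $O(u^5)$,
\begin{align*}
T_1&=-\frac{2u}\ttk-1-\frac{6u\tte}\ttk-2u^2-\frac32\tte+\frac72\ttk u-\frac14\ttk^2-2u^4,\\
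T_2&=2+4u^2+\tte-4\ttk u+\frac12\ttk^2,\\
T_3&=-\frac{2u}\ttk+1+\frac{2u\tte}\ttk-2u^2-\frac12\tte-\frac12\ttk u+\frac14\ttk^2 .
\end{align*}
By \eqref{sizes},
$$T_1+T_2-T_3=4u^2-\frac{8u\tte}\ttk-2u^4+O(u^5)=-2u^4+O(u^5)\sim-\frac{8g^2}{j^2}.$$
Choose $\m$ so that $g^2\geqslant C_I$. The main term of \eqref{wT} then has modulus at least $c\,l^2j^2$, which dominates $l^3$.
\end{proof}

We now fix $M\triangleq48(s+1)$, then $\m$, and then a triple with $\mathtt w\neq0$. From here on constants may depend on these choices, and the only small parameter is $\eps$.

Take $|A_i|=\eps$ and put $\nu\triangleq\mathtt c\jmath-\omega=\bar\mu+O(\eps^2)$. By Lemma \ref{lem triple}-(i) and the intermediate value theorem, we can choose $\lambda=\lambda(\eps)\to\lambda_*$ so that $n^*\cdot\nu=0$. Define
$$A_i(t)\triangleq\eps e^{-\ii\omega_it},\qquad r^a(t,\theta)\triangleq R(Z),\qquad\xi(t,\theta)\triangleq\theta-\mathtt ct+\Xi(Z),$$
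and write $V$ for $V(r^a)$. Lemma \ref{lem formal} gives
\begin{equation}\label{approx}
\partial_tr^a+\partial_\theta\mathcal P(r^a)=\partial_\theta\mathcal R,\qquad(\partial_t+V\partial_\theta)\xi=U(t,\xi),
\end{equation}
where, uniformly in time and in any fixed $C^k$ norm,
$$\mathcal R=O(\eps^{M+1}),\qquad U=2\mathtt w\eps^3\cos(L\xi)+O(\eps^4).$$
The main part of $U$ has a zero $\xi_*$ at which its derivative is $-\sigma$, with
$$\sigma\triangleq2|\mathtt w|L\eps^3\asymp\eps^3 .$$

\subsection{Stability in $L^2$}

Let $\mathcal H$ be the space of real $2\pi/\m$-periodic $L^2$ functions with zero mean, and let $\|\cdot\|$ be its norm. Let $r$ solve \eqref{cde} with a small smooth datum in $\mathcal H$, and put $z\triangleq r-r^a$. The following estimate holds up to the time $T^*$ of Lemma \ref{lem steep}. It does not require the slope of $z$ to be small.

\begin{prop}\label{prop stab}
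Let $\eps$ be small and $\delta_1\triangleq\|z(0)\|+\eps^M$. If $t<T^*$ and $\|z\|\leqslant\sigma^8$ on $[0,t]$, then
$$\|z(t)\|\leqslant C\sigma^{-5}\delta_1e^{\sigma t}.$$
\end{prop}

\begin{proof}
$\blacktriangleright$ \emph{The nonlinear term.} Since $|\partial_\theta z|\leqslant2$, we have $\|z\|_\infty\leqslant C\|z\|^{2/3}$. Let $\Psi^a\triangleq\Psi_{D[r^a]}$ and $\psi\triangleq\Psi_{D[r]}-\Psi^a$. By \eqref{layer}, \eqref{Gbounds} and the Cauchy--Schwarz inequality,
\begin{equation}\label{psi}
\|\psi\|_{C^2(|y|\leqslant1/4)}\leqslant C\|z\| .
\end{equation}
The equation for $z$ is
$$\mathcal Lz=-\partial_\theta(\mathcal N+\mathcal R),\qquad\mathcal Lz\triangleq\partial_tz+\partial_\theta(Vz+Kz),$$
where $K$ has kernel $\mathcal G(\theta-\theta',r^a(\theta),r^a(\theta'))$, and $\mathcal N=\mathfrak n_1(\theta,z(\theta))+\mathfrak n_2(\theta)$ with
$$\mathfrak n_1(\theta,\zeta)\triangleq\Psi^a(\theta,r^a+\zeta)-\Psi^a(\theta,r^a)-V\zeta,\qquad\mathfrak n_2\triangleq\psi(\theta,r)-Kz .$$
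Since $\Psi^a\in C^3$, we have $|\mathfrak n_1|+|\partial_\theta\mathfrak n_1|\leqslant C\zeta^2$. Next, $\mathfrak n_2$ equals
$$\int_0^{2\pi}\!\!\int_0^{z(\theta')}\Big[\mathcal G\big(\theta-\theta',r(\theta),r^a(\theta')+\zeta\big)-\mathcal G\big(\theta-\theta',r^a(\theta),r^a(\theta')\big)\Big]d\zeta\,d\theta' .$$
The logarithmic bound on the second derivatives of $\mathcal G$ therefore gives
$$|\mathfrak n_2|+\big|\partial_\theta\mathfrak n_2-z_\theta\,\partial_y\psi(\theta,r)\big|\leqslant C\|z\|_\infty\|z\| .$$
We deduce that, for any $a\in C^1$,
\begin{equation}\label{NL}
\|\mathcal N\|\leqslant C\|z\|^{5/3},\qquad\Big|\int az\,\partial_\theta\mathcal N\,d\theta\Big|\leqslant C\|a\|_{C^1}\|z\|^{8/3}.
\end{equation}
For the contribution of $\mathfrak n_1$ to the second bound, integrate by parts. Then integrate by parts again, using $z_\theta\mathfrak n_1(\theta,z)=\frac d{d\theta}\int_0^z\mathfrak n_1d\zeta+O(|z|^3)$. For $\mathfrak n_2$, write $zz_\theta=\frac12(z^2)_\theta$, integrate by parts and use \eqref{psi}.

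$\blacktriangleright$ \emph{Reduction of the linear operator.} Define $\tilde z$ by $\tilde z\,d\xi=z\,d\theta$. By \eqref{approx}, the operator $\mathcal L$ becomes $\partial_t+\partial_\xi(U+\mathsf K)$. The kernel of $\mathsf K$ is $G(X(\xi)-X(\xi'))$, where $X$ parametrizes $\partial D[r^a]$ by $\xi$. After a rotation by the angle $-\mathtt ct$, this parametrized curve depends only on
$$A'\triangleq(A_ie^{\ii\jmath_i\mathtt ct})_i=(\eps e^{\ii\nu_it})_i .$$

Let $\mathscr S$ be the algebra of operators $T$ on $\mathcal H$ for which $\partial_\xi T$ and $T\partial_\xi$ are bounded. By \eqref{kernel}, $\partial_\xi\mathsf K$ is a smooth function of $A'$ with values in $\mathscr S$, equal to $-\ii\mu(D)$ at $A'=0$. By rotation and reflection invariance, each Taylor coefficient of charge $n$ maps $e^{\ii p\xi}$ to an imaginary multiple of $e^{\ii p'\xi}$, where $p'=p+n\cdot\jmath$. The multiple is $O(1/|p|)$.

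We construct cubic polynomials $\mathsf B=\mathrm{Id}+\cdots$ and $\mathsf D=\ii\mu(D)+\cdots$ in $(A',\bar A')$, with higher coefficients in $\mathscr S$, such that
$$\nu\cdot\partial_\varphi\mathsf B-\mathsf B\,\partial_\xi\mathsf K=\mathsf D\mathsf B+O(\eps^4).$$
For each monomial of charge $n$ and each $p$, this requires
$$\ii\big(n\cdot\bar\mu+\mu_p-\mu_{p'}\big)\mathsf B_{p'p}-\mathsf D_{p'p}=\text{a term determined by lower degrees}.$$
By induction the right side is imaginary and $O(1/|p|)$, while $\mathsf B_{p'p}$ is real. We take $\mathsf B_{p'p}=0$ in the following three cases, and $\mathsf D_{p'p}=0$ in all others.
\begin{enumerate}[label=(\alph*)]
\item $n=0$. These terms form a skew-adjoint Fourier multiplier.
\item $|n|=2$ and $|p|,|p'|\in\{j,k,l\}$. These terms have the form $\Pi\,O(\eps^2)\,\Pi$, where $\Pi$ is the projection onto the modes $\pm j,\pm k,\pm l$.
\item $n=\pm n^*$ and $|p|,|p'|>p_0$. These terms are cubic and have norm at most $C\eps^3/p_0$. We fix $p_0$, independently of $\eps$, so that this is at most $\sigma/8$.
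\end{enumerate}
The other divisors do not vanish at $\lambda_*$, by Lemma \ref{lem triple}-(iii). For $n=\pm n^*$ only finitely many are used. For the other charges they tend to $n\cdot\bar\mu\neq0$ as $|p|\to\infty$. So they are uniformly bounded away from zero for $\lambda$ near $\lambda_*$.

The map $z\mapsto f\triangleq\mathsf B\tilde z$ is uniformly bounded and invertible on $\mathcal H$. It conjugates $\mathcal L$ to an operator $\partial_t-\mathsf L$. Since $\mathsf B^{\pm1}-\mathrm{Id}=O(\eps)$ in $\mathscr S$ and $U=O(\eps^3)$ in $C^1$, we have
$$\mathsf L=-\partial_\xi(U\,\cdot)+\mathsf D+O(\eps^4),$$
with a bounded remainder. Consequently, for every $f\in\mathcal H\cap H^1$,
\begin{equation}\label{dissip}
\langle\mathsf Lf,f\rangle\leqslant\big(\tfrac12\sigma+\tfrac18\sigma+C\eps^4\big)\|f\|^2+C\eps^2\|\Pi f\|^2 .
\end{equation}

$\blacktriangleright$ \emph{The six tangential directions.} Let $\mathbf f_1,\dots,\mathbf f_6$ be the images of $\partial_{|Z_i|}R$ and $\eps^{-1}\partial_{\varphi_i}R$ under the map $z\mapsto f$. Up to $O(\eps)$ in $H^1$, they equal $2\cos(\jmath_i\xi+\nu_it)$ and $-2\sin(\jmath_i\xi+\nu_it)$. The functions $\partial_t\mathbf f_i$ and $\mathsf L^*\mathbf f_i$ are bounded in $L^2$. Differentiating \eqref{formal1} at fixed $\lambda$ gives
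$$\mathcal L\big(\eps^{-1}\partial_{\varphi_i}R\big)=O(\eps^M),\qquad\mathcal L\big(\partial_{|Z_i|}R\big)=\partial_{|Z_i|}\omega\cdot\partial_\varphi R+O(\eps^M).$$
Thus $(\partial_t-\mathsf L)\mathbf f_i=\sum_h\mathsf N_{hi}\mathbf f_h+O(\eps^M)$, where $\mathsf N$ is a bounded constant matrix with $\mathsf N^2=0$.

Write $f=f^\perp+\sum_i\mathbf c_i\mathbf f_i$, with $f^\perp$ orthogonal to every $\mathbf f_i$. Then $\|\Pi f^\perp\|\leqslant C\eps\|f^\perp\|$, and
\begin{equation}\label{fperp}
(\partial_t-\mathsf L)f^\perp=-\mathsf B\partial_\xi\mathcal N-\sum_i(\dot{\mathbf c}+\mathsf N\mathbf c)_i\mathbf f_i+O(\eps^M).
\end{equation}
Apply \eqref{NL} with $a=1/\partial_\theta\xi$, and use $\mathsf B^*\mathsf B-\mathrm{Id}\in\mathscr S$. This gives
$$|\langle\mathsf B\partial_\xi\mathcal N,f\rangle|\leqslant C\|z\|^{8/3},\qquad|\langle\mathsf B\partial_\xi\mathcal N,\mathbf f_i\rangle|\leqslant C\|z\|^{5/3}.$$
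We now pair \eqref{fperp} with $f^\perp$ and with the $\mathbf f_i$, and use \eqref{dissip}:
\begin{align*}
\tfrac d{dt}\|f^\perp\|^2&\leqslant\tfrac32\sigma\|f^\perp\|^2+C\big(\|z\|^{8/3}+\eps^M\|z\|\big),\\
|\dot{\mathbf c}+\mathsf N\mathbf c|&\leqslant C\big(\|f^\perp\|+\|z\|^{5/3}+\eps^M\big).
\end{align*}

$\blacktriangleright$ \emph{Conclusion.} Let $S\triangleq\sup_{t'\leqslant t}e^{-\sigma t'}\|z(t')\|$. Since $\|z\|\leqslant\sigma^8$, the first inequality gives
$$e^{-\sigma t'}\|f^\perp(t')\|\leqslant C\big(\delta_1+\sigma^{13/6}S+(\delta_1S/\sigma)^{1/2}\big).$$
Since $|e^{-t\mathsf N}|\leqslant C(1+t)$, the second inequality gives the same bound for $\mathbf c$, multiplied by $\sigma^{-2}$. Hence
$$S\leqslant C\big(\sigma^{-2}\delta_1+\sigma^{1/6}S+\sigma^{-5/2}(\delta_1S)^{1/2}\big).$$
For small $\sigma$ this implies $S\leqslant C\sigma^{-5}\delta_1$.
\end{proof}

\subsection{Construction of an overturning solution}

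\begin{proof}[Proof of Proposition \ref{prop over}]
Define $\theta_*$ by $\xi(0,\theta_*)=\xi_*$. Choose $N\in\m\mathbb N$ between $\sigma^{-16}$ and $2\sigma^{-16}$, and set
$$\mathtt p_0\triangleq N^{-s},\qquad r_0(\theta)\triangleq r^a(0,\theta)+\frac{\mathtt p_0}N\sin\big(N(\theta-\theta_*)\big).$$
This is a trigonometric polynomial in $\mathcal H$ with $\|r_0\|_{C^s}=O(\eps)$. By the choice of $M$, we have $\delta_1\leqslant C\sigma^{16}\mathtt p_0$. Define $T$ by $\mathtt p_0e^{3\sigma T/2}=8$. By Lemma \ref{lem steep} it suffices to show that $T^*\leqslant T$, so assume the contrary. Proposition \ref{prop stab} and a continuity argument give
\begin{equation}\label{zsmall}
\|z(t)\|+\eps^M\leqslant C\sigma^{11}\mathtt p_0e^{\sigma t}\leqslant C\sigma^{11}\qquad\text{on }[0,T].
\end{equation}
In the coordinates $\theta$ and $\zeta\triangleq y-r^a(t,\theta)$, particles move by $\dot\theta=H_\zeta$ and $\dot\zeta=-H_\theta$, where
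$$H\triangleq V\zeta+\mathfrak n_1(\theta,\zeta)+\psi(\theta,r^a+\zeta)+\mathcal R .$$
Follow the boundary particle $(\theta(t),\zeta(t))$ which starts at $(\theta_*,0)$. Evaluate $J\triangleq\partial_\theta\xi=1+O(\eps)$ and $\mathtt p\triangleq\partial_\theta z$ along it.

As long as $|\zeta|\leqslant\eps^4$, we have $\dot\theta=V+O(\eps^4)$ by \eqref{psi} and \eqref{zsmall}. So $\dot\xi=2\mathtt w\eps^3\cos(L\xi)+O(\eps^4)$, and $\xi$ stays within $O(\eps)$ of the attracting point $\xi_*$. Differentiating the second identity of \eqref{approx} in $\theta$, we obtain
\begin{equation}\label{strain}
-V_\theta=\dot J/J+\sigma+O(\eps^4).
\end{equation}
Also $\dot\zeta=-V_\theta\zeta+O(\zeta^2+\|z\|+\eps^M)$. Gronwall's lemma applied to $\zeta/J$ gives
$$|\zeta(t)|\leqslant C\sigma^{10}\mathtt p_0e^{5\sigma t/4}\leqslant C\sigma^{10}.$$
By continuity, this bound and \eqref{strain} hold on all of $[0,T]$.

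The slope of the transported boundary satisfies
$$\dot{\mathtt p}=-H_{\theta\theta}-2H_{\theta\zeta}\mathtt p-H_{\zeta\zeta}\mathtt p^2,\qquad\mathtt p(0)=\mathtt p_0 .$$
Here $H_{\zeta\zeta}=b+o(1)<0$. Since $\Psi^a\in C^3$ and $V$ is smooth, both $H_{\theta\theta}$ and $H_{\theta\zeta}-V_\theta$ are $O(|\zeta|+\|z\|+\eps^M)$. So, as long as it is positive, $\tilde{\mathtt p}\triangleq\mathtt p/J^2$ obeys
$$\frac{d\tilde{\mathtt p}}{dt}\geqslant\frac74\sigma\tilde{\mathtt p}-C\sigma^{10}\mathtt p_0e^{5\sigma t/4}.$$
It starts above $\frac12\mathtt p_0e^{3\sigma t/2}$, which is a strict subsolution for small $\eps$. Hence $\tilde{\mathtt p}(T)\geqslant4$, and $\|\partial_\theta r(T)\|_\infty>1$. This contradicts $T<T^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $s\geqslant1$ and $\delta\leqslant\delta_0$. If $D_t$ is a solution with parameter $\alpha'$, then $aD_t$ is a solution with parameter $a\alpha'$. Moreover
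$$aD[r]=D\big[a^2r+\tfrac12(a^2-1)\big].$$
Apply Proposition \ref{prop over} with a short interval $I$ around $1/\alpha$ and with $\delta/4$ in place of $\delta$. It gives an overturning solution for some $\alpha'$ close to $\alpha$. Dilating by $a=\alpha/\alpha'$, we obtain an overturning solution with parameter $\alpha$ and $\|r_0\|_{C^s}<\delta$. It filaments by Theorem \ref{irrev}-(i).

For the last assertion, let $\mathcal O_s$ be the set of $\alpha$ for which some $\pi$-periodic trigonometric polynomial, with zero mean and $C^s$ norm less than $1/s$, overturns. This set is dense by Proposition \ref{prop over}. It is open, because a small change of $\alpha$ amounts to a small dilation of the datum. Every $\alpha\in\bigcap_{s\geqslant1}\mathcal O_s$ has the required property.
\end{proof}

\appendix
\section{Properties of the Kelvin frequencies}

The Fourier coefficients of $G$ on the unit circle are, see \cite[Section 3]{R},
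\begin{equation}\label{fourier}
\int_0^{2\pi}G(e^{\ii\theta}-1)e^{-\ii p\theta}d\theta=-\frac1{2|p|}+I_{|p|}(\lambda)K_{|p|}(\lambda)=-\frac{\mu_p}p,\qquad p\neq0 .
\end{equation}
We also use two classical integrals \cite[Chapter XIII]{Wa}. For integers $p>n\geqslant0$,
\begin{equation}\label{bessel}
\int_0^\infty\frac{tJ_p(t)^2}{t^2+\lambda^2}dt=I_p(\lambda)K_p(\lambda),\qquad\int_0^\infty\frac{J_p(t)^2}{t^{2n+1}}dt=\frac{(2n)!\,(p-n-1)!}{2^{2n+1}(n!)^2(p+n)!}.
\end{equation}

\begin{lem}\label{lem mu}
Let $I\subset(0,\infty)$ be a compact interval. Then $\mu_p>0$ for $p\geqslant1$, and uniformly on $I$,
\begin{equation}\label{muasym}
\frac4{\lambda^2}\mu_p=\frac1{p^2+c_\lambda}+O(p^{-6}),\qquad c_\lambda\triangleq\frac34\lambda^2-1 .
\end{equation}
For large $p$, the sequence $\mu_p$ is strictly decreasing and strictly convex. The map $p\mapsto\mu_p$ is injective on $\mathbb Z\setminus\{0\}$ for all but finitely many $\lambda\in I$.
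\end{lem}

\begin{proof}
By \eqref{bessel},
$$\mu_p=p\int_0^\infty\frac{\lambda^2}{t^2+\lambda^2}\,\frac{J_p(t)^2}t\,dt>0 .$$
The first factor of the integrand equals $\lambda^2t^{-2}-\lambda^4t^{-4}$ up to an error at most $\lambda^6t^{-6}$. Hence
$$\mu_p=\frac{\lambda^2}{4(p^2-1)}-\frac{3\lambda^4}{16(p^2-1)(p^2-4)}+O(p^{-6}),$$
which is \eqref{muasym}. The first and second differences of $4\lambda^{-2}\mu_p$ are therefore asymptotic to $-2p^{-3}$ and $6p^{-4}$.

It follows that only finitely many pairs $0<p<q$ can satisfy $\mu_p=\mu_q$ somewhere on $I$. For each such pair, $\mu_p-\mu_q$ is analytic in $\lambda>0$. It is not identically zero, because $\lambda^{-2}\mu_p\to\frac1{4(p^2-1)}\in(0,\infty]$ as $\lambda\to0$. So it has finitely many zeros in $I$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BHM} M. Berti, Z. Hassainia, N. Masmoudi, \emph{Time quasi-periodic vortex patches of Euler equation in the plane}, Invent. Math. 233 (2023).
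\bibitem{BH} J. Biello, J. K. Hunter, \emph{Nonlinear Hamiltonian waves with constant frequency and surface waves on vorticity discontinuities}, Comm. Pure Appl. Math. 63 (2010).
\bibitem{Bi} G. D. Birkhoff, \emph{Surface transformations and their dynamical applications}, Acta Math. 43 (1922).
\bibitem{Bo} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume (2000).
\bibitem{Br} J. Brownfield, \emph{Stability of the Rankine vortex and perimeter growth in vortex patches}, arXiv:2511.09772.
\bibitem{Bu} J. Burbea, \emph{Motions of vortex patches}, Lett. Math. Phys. 6 (1982).
\bibitem{CJ} K. Choi, I.-J. Jeong, \emph{Growth of perimeter for vortex patches in a bulk}, arXiv:2009.02049.
\bibitem{CDG} A. Constantin, D. Dritschel, P. Germain, \emph{On the onset of filamentation on two-dimensional vorticity interfaces}, arXiv:2410.07807.
\bibitem{D} D. G. Dritschel, \emph{The repeated filamentation of two-dimensional vorticity interfaces}, J. Fluid Mech. 194 (1988).
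\bibitem{DEJ} T. D. Drivas, T. M. Elgindi, I.-J. Jeong, \emph{Twisting in Hamiltonian flows and perfect fluids}, arXiv:2305.09582.
\bibitem{HHM} Z. Hassainia, T. Hmidi, N. Masmoudi, \emph{KAM theory for active scalar equations}, arXiv:2110.08615.
\bibitem{He} M. R. Herman, \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau}, Ast\'erisque 103--104 (1983).
\bibitem{HR} T. Hmidi, E. Roulley, \emph{Time quasi-periodic vortex patches for quasi-geostrophic shallow-water equations}, arXiv:2110.13751.
\bibitem{HXX} T. Hmidi, L. Xue, Z. Xue, \emph{Unified theory on V-states structures for active scalar equations}, arXiv:2312.02874.
\bibitem{HMR} D. D. Holm, J. E. Marsden, T. S. Ratiu, \emph{The Euler--Poincar\'e equations and semidirect products with applications to continuum theories}, Adv. Math. 137 (1998).
\bibitem{LMMT} B. Langella, A. Maspero, F. Murgante, S. Terracina, \emph{Transfer of energy for pure-gravity water waves with constant vorticity}, arXiv:2604.08343.
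\bibitem{MR} G. M. Marin, E. Roulley, \emph{Filamentation near monotone zonal vortex caps}, arXiv:2505.12197.
\bibitem{MM} A. Maspero, F. Murgante, \emph{One dimensional energy cascades in a fractional quasilinear NLS}, arXiv:2408.01097.
\bibitem{OS} M. Oliver, S. Shkoller, \emph{The vortex blob method as a second-grade non-Newtonian fluid}, Comm. Partial Differential Equations 26 (2001).
\bibitem{PFZ} L. M. Polvani, G. R. Flierl, N. J. Zabusky, \emph{Filamentation of unstable vortex structures via separatrix crossing: a quantitative estimate of onset time}, Phys. Fluids A 1 (1989).
\bibitem{R} E. Roulley, \emph{Periodic and quasi-periodic Euler-$\alpha$ flows close to Rankine vortices}, arXiv:2208.13109.
\bibitem{SV} T. C. Sideris, L. Vega, \emph{Stability in $L^1$ of circular vortex patches}, Proc. Amer. Math. Soc. 137 (2009).
\bibitem{WP} Y. H. Wan, M. Pulvirenti, \emph{Nonlinear stability of circular vortex patches}, Comm. Math. Phys. 99 (1985).
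\bibitem{Wa} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, second edition, Cambridge University Press, 1944.
\bibitem{We} H. Weyl, \emph{\"Uber die Gleichverteilung von Zahlen mod.\ Eins}, Math. Ann. 77 (1916).
\end{thebibliography}
\end{document}
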